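# Strict inequalities for optimal paths in 2D invasion percolation

Claude

*Autonomous unpublished manuscript*

**Abstract.** Invasion percolation on $\mathbb Z^2$ can be run with or without the edges that close loops. Without them it produces a subtree of the minimal spanning tree, whose paths are the optimal paths of the strong disorder model. Simulations give these paths a length exponent near $1.22$, strictly between the shortest path exponent ($1.13$) and the backbone exponent ($1.64$) of critical percolation. We prove both strict inequalities, in a form that does not require the exponents to exist. In particular, deleting the loops of the invasion cluster stretches its distances and slows its random walk by polynomial factors. The main tool is a pattern theorem for paths of the minimal spanning tree.

## 1. Introduction

### 1.1. The model

Give the nearest-neighbour edges of $\mathbb Z^2$ independent weights $\tau_e$, uniform on $[0,1]$. Start from the origin and repeatedly add the lightest new edge that touches the current graph. The limit $\mathcal S$ is the *invasion percolation cluster*. If edges that would close a cycle are skipped, the same vertices are reached and the limit is the *invasion tree*. The invasion trees of all vertices together form the *minimal spanning tree* $T$, which is almost surely connected [CCN, AM, LPS].

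A path of $T$ minimizes the largest weight between its ends, and so does each of its subpaths. Physicists know it as the optimal path in the limit of strong disorder. Away from its ends it runs inside critical clusters, apart from a few edges that join them. Its length therefore lies between the chemical distance and the size of the backbone. At scale $n$ the three quantities are expected to grow with exponents
$$d_{\min}\approx1.13,\qquad d_{\rm opt}\approx1.22,\qquad d_{\rm bb}\approx1.64$$
[ZYDZ, DD, SM, NQSZ]. Cieplak, Maritan and Banavar [CMB] proposed in 1994 that optimal paths form a new universality class; see also [JR].

Aizenman, Burchard, Newman and Wilson [ABNW] showed that limits of optimal paths have dimension bounded away from $1$ and $2$. On the triangular lattice, Garban, Pete and Schramm [GPS] constructed the scaling limit of $T$ and bounded the dimension of its paths by $d_{\rm bb}$. On the same lattice $d_{\rm bb}$ was computed in [NQSZ], and $d_{\min}$ was recently shown to exist in [DMMY]. To our knowledge, neither inequality in
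$$d_{\min}<d_{\rm opt}<d_{\rm bb}$$
was known. We prove both. The first is the main result.

Damron and Sapozhnikov [DS] showed that the invasion is nearly independent on exponentially growing scales around its starting point. This describes an optimal path near one of its ends. The length of the path, however, is carried by its middle, where the weights are conditioned on a rare and non-monotone event. Our substitute for independence is a pattern theorem: a local configuration that can appear on a low-weight optimal path appears with positive density on all long ones.

Several ideas come from earlier work. Pattern theorems go back to Kesten [K63], and our use of local modification is in the spirit of [vdBK]. Shortening a distinguished path by bypassing detours on all scales is the strategy of Damron, Hanson and Sosoe [DHS], who applied it to the lowest crossing. Repeatedly improving the comparison constant between two notions of length is an idea of Gwynne and Miller [GM]. The regularity estimates in Section 3 are discrete forms of results in [ABNW, GPS].

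### 1.2. Notation

Distances and diameters refer to the supremum norm $|\cdot|$. We write $B(x,n)$ for the box of radius $n$, $\partial B(x,n)$ for its boundary, and $\operatorname{Ann}(x;m,n)=B(x,n)\setminus B(x,m)$. The centre is omitted when it is $0$. The set of vertices within Euclidean distance $r$ of $x$ is $D(x,r)$.

Paths are self-avoiding. The number of edges of $\gamma$ is $|\gamma|$, and $\gamma[x,y]$ is its subpath from $x$ to $y$. An edge and its dual are *$p$-open* if $\tau_e<p$ and *$p$-closed* otherwise. *Open* and *closed* refer to $p_c=1/2$. Let $\pi_2(k,n)$ be the probability that two disjoint open paths cross $\operatorname{Ann}(k,n)$, and put $\pi_2(n)=\pi_2(1,n)$. Let $\pi_4(n)$ be the critical probability of four alternating arms to distance $n$.

The *shortcut length* $\psi(\gamma)$ is the length of a shortest path that joins the ends of $\gamma$ using only edges of $\gamma$ and open edges within distance $\operatorname{diam}\gamma$ of $\gamma$. Clearly $\psi(\gamma)\le|\gamma|$.

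We write $\|X\|_q$ for the $L^q$ norm. Constants $c,C$ are positive and finite and may change from line to line.

### 1.3. Main results

#### 1.3.1. The two inequalities

**Theorem 1.** *There are $\delta>0$ and $C$ such that, for every $n$, the following holds with probability at least $1-Cn^{-\delta}$. Every path $\gamma$ of $T$ in $B(n)$ with $\operatorname{diam}\gamma\ge n^{1-\delta}$ satisfies*
$$\psi(\gamma)\le n^{-\delta}|\gamma|.$$

The expected size of the critical backbone in $B(n)$ is of order $n^2\pi_2(n)$.

**Theorem 2.** *There are $\delta>0$ and $C$ such that, for every $n$,*
$$\mathbb E\max\{|\gamma|:\gamma\text{ a path of }T\text{ in }B(n)\}\le Cn^{2-\delta}\pi_2(n).$$

#### 1.3.2. Consequences

Let $d_T$ and $d_{\mathcal S}$ be the graph distances in $T$ and $\mathcal S$, and let $d_{\rm chem}$ be the graph distance in a critical cluster.

**Corollary 1.** *There is $\delta>0$ for which the following hold.*

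1. *Almost surely, $d_{\mathcal S}(0,x)\le|x|^{-\delta}d_T(0,x)$ for all but finitely many $x\in\mathcal S$.*
2. *With probability tending to one, $d_{\rm chem}(x,y)\le n^{-\delta}d_T(x,y)$ for all $x,y\in B(n)$ that lie in the same critical cluster and satisfy $|x-y|\ge n^{1-\delta}$.*

Given the weights, let $H_n$ be the expected time for simple random walk on $\mathcal S$, started at $0$, to reach $\partial B(n)$. Let $H_n^{\rm tree}$ be the same quantity for the invasion tree.

**Corollary 2.** *There is $\delta>0$ such that $\mathbb P(H_n\le n^{-\delta}H_n^{\rm tree})\to1$.*

**Remark.** We do not determine the exponents or prove that they exist, and our $\delta$ is far smaller than the gaps seen numerically. The proofs do not use conformal invariance.

### 1.4. Structure of the paper

Section 2 collects facts about near-critical percolation, and Section 3 derives regularity properties of optimal paths. The pattern theorem is proved in Section 4. In Section 5 we use it to show that all optimal paths of a given scale have comparable length. Section 6 proves Theorems 1 and 2, and Section 7 the corollaries. Two general inequalities are proved in the Appendix.

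## 2. Correlation length

### 2.1. Definition

For $p>p_c$, let $L(p)$ be the least $n$ such that $[0,n]^2$ has a $p$-open horizontal crossing with probability at least $1-\varepsilon_0$, where $\varepsilon_0$ is a small fixed number. Put
$$p_n=\sup\{p:L(p)>n\},\qquad\lambda_n=1-p_n .$$
Then $p_n\downarrow p_c$ and $\lambda_n\uparrow p_c$.

### 2.2. Properties

We use the Harris and BK inequalities and the following known facts. General references are [K87, N].

**(P1)** (RSW) For each $K$ there is $c>0$ with the following property. If $t\in[\lambda_m,p_m]$ and $k\le Km$, a $4k\times k$ rectangle has a $t$-open lengthwise crossing with probability at least $c$. The same holds for $t$-closed dual crossings. Circuits and paths along corridors are built from these by the Harris inequality.

**(P2)** A $\lambda_m$-open path joins $B(m)$ to $\partial B(k)$ with probability at most $Ce^{-ck/m}$. The same holds for $p_m$-closed dual paths.

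**(P3)** We have $(p_m-p_c)m^2\pi_4(m)\asymp1$, and $\pi_4(Km)\asymp\pi_4(m)$ for fixed $K$.

**(P4)** ([GPS, Proposition 1.3]; see also [DSV, Lemma 6.3].) Fix $K$ and a cyclic sequence of primal and dual arms. For $r\le R\le Km$, consider the event that these arms cross $\operatorname{Ann}(r,R)$ disjointly, with the primal arms $p_m$-open and the dual arms $\lambda_m$-closed. Its probability is at most a constant times that of the corresponding critical event.

**(P5)** At $p_c$, the six arms (open, open, closed, open, open, closed) cross $\operatorname{Ann}(r,R)$ with probability at most $C(r/R)^{2+c}$. This follows from the five-arm estimate [KSZ, N] and Reimer's inequality.

**(P6)** ([GPS, Remark 1.4].) For $k\le l\le n$ we have $\pi_2(k,l)\pi_2(l,n)\le C\pi_2(k,n)$. Also $\pi_2(k,4k)\ge c$.

## 3. Properties of optimal paths

Let $T(G)$ be the minimal spanning tree of a finite connected weighted graph $G$, with ties broken by a fixed order of the edges. A path is *optimal in $G$* if it lies in $T(G)$, and $[x,y]$ denotes the tree path from $x$ to $y$. The following facts are standard.

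**(O1)** An edge is outside $T(G)$ if and only if a path of lighter edges joins its ends. If $\gamma$ is optimal, every path with the same ends has an edge at least as heavy as the heaviest edge of $\gamma$.

**(O2)** A path stays optimal when weights off it are raised, and when $G$ is replaced by a connected subgraph containing it. A path of $T$ is optimal in every box containing it.

**(O3)** If $G$ is a plane graph, the duals of the edges outside $T(G)$ form the minimal spanning tree $T^*$ of the dual graph for the weights $1-\tau$. For $f\in T(G)$, the circuit $C_f$ in $T^*\cup\{f^*\}$ separates the two components of $T(G)\setminus\{f\}$, and all its weights are at least $\tau_f$.

A vertex or edge of a tree is *$k$-deep* if two otherwise disjoint tree paths leave it in different directions and reach distance $k$ from it.

**Lemma 1.** *Let $\delta\in(0,1/4]$ and $\beta>0$. There are $\varepsilon,\rho>0$ and $M$ such that, for all large $n$ and $m=\varepsilon n$, some event determined by the weights in $B(8n)$ has probability at least $1-\beta$ and implies the following for $T(\Lambda)$, for every box $\Lambda\supset B(8n)$.*

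*(a) All $\lambda_m$-open paths and $p_m$-closed dual paths in $B(7n)$ have diameter less than $\delta n/100$.*

*(b) Every $\delta n$-deep edge in $B(5n)$ is $p_m$-open, and at most $M$ of these edges are $\lambda_m$-closed.*

*(c) If $x,y\in B(5n)$ are $\delta n$-deep and $|x-y|\le\rho n$, then $\operatorname{diam}[x,y]\le\delta n$.*

*(d) Suppose that a tree path $\gamma$ passes through $x\in B(4n)$ and reaches $\partial B(x,3\delta n)$ on both sides of $x$. Then there are $a,b\in\lceil\rho n\rceil\mathbb Z^2\cap\operatorname{Ann}(x;\delta n,3\delta n)$ such that $[a,b]$ contains the maximal subpath of $\gamma$ through $x$ in $B(x,\delta n)$.*

**Proof.** Write $\lambda=\lambda_m$, $p=p_m$ and $k=\delta n$. By (P2), (a) fails with probability at most $C\varepsilon^{-2}e^{-c\delta/\varepsilon}$. Fix $\varepsilon$ to make this small, and assume (a).

Every $(k/10)$-deep edge $f$ in $B(6n)$ is $p$-open. Otherwise $C_f$ is $p$-closed, and by (a) it is too small to enclose either component. In particular, the two paths that witness $k$-depth are $p$-open until they reach distance $k/10$.

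(b) A $k$-deep $\lambda$-closed edge $f$ has $\tau_f\in[\lambda,p)$. It has two $p$-open arms to distance $k/10$, and these alternate with two $\lambda$-closed dual arms taken from $C_f$. By (P3) and (P4), the expected number of edges in $B(5n)$ with these properties is at most $Cn^2(p-\lambda)\pi_4(k/10)\le C(\delta,\varepsilon)$. Markov's inequality gives $M$.

(c) Let $\rho<\delta/1000$ and suppose that $\operatorname{diam}[x,y]>k$. By (a), $[x,y]$ has a $\lambda$-closed edge $f$ at distance between $k/8$ and $k/4$ from $x$. Stop the two arms of $x$ and the two arms of $y$ at distance $k/10$. They are $p$-open and avoid $f$, so $C_f$ separates the first pair from the second. Hence the six arms of (P5) cross $\operatorname{Ann}(x;2\rho n,k/20)$, with primal arms $p$-open and dual arms $\lambda$-closed. Cover $B(5n)$ by boxes of radius $\rho n$. By (P4) and (P5), this happens for some $x$ with probability at most $C(\delta,\varepsilon)\rho^c$.

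The proofs of (a)–(c) use only that the graph is a plane graph which agrees with the lattice in $B(7n)$. So they also apply to $T^*$.

(d) Apply (c) to $T^*$ with $\delta/100$ in place of $\delta$, and call the resulting constant $10\rho'$; we may assume $\rho'<\delta/10^4$. Say that a non-tree edge $e$ is *wide* if the tree path between its ends has diameter at least $k/10$. The two components of $T^*\setminus\{e^*\}$ span the inside and the outside of the corresponding cycle. So the endpoints of $e^*$ are then $(k/100)$-deep in $T^*$.

Let $P$ be one side of $\gamma$, running from $x$ to its first vertex on $\partial B(x,3k)$. Let $\Sigma$ be the boundary of the square with centre $x$ and half-side $\lfloor2k\rfloor+1/4$. Cut $\Sigma$ into arcs at the points where it crosses duals of wide edges. The vertices whose unit squares meet a given arc are joined to each other by tree paths within distance $k/10+1$ of $\Sigma$. Since $P$ crosses $\Sigma$ an odd number of times, it crosses some arc $I$ an odd number of times.

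We claim that some point of $I$ is farther than $2\rho'n$ from all wide edges. Suppose not. Choose points $y_0,\dots,y_J$ running through $I$ at spacing at most $1$. Join each $y_j$, by a curve in general position, to an endpoint $w_j$ of a wide dual edge within distance $3\rho'n$. At the ends of $I$ use the wide dual edges on which they lie; if $I=\Sigma$, use the same curve for $y_0=y_J$.

The path of $T^*$ from $w_j$ to $w_{j+1}$ has diameter at most $k/100$. With the two joining curves and the piece of $I$ from $y_j$ to $y_{j+1}$, it forms a loop of diameter at most $k/10$. The ends of $P$ are far from this loop, so $P$ crosses it an even number of times. But $P$ does not cross $T^*$. Summing over $j$ shows that $P$ crosses $I$ an even number of times, a contradiction.

The claim gives a box of radius $\rho'n$ that meets $I$ and contains no wide edge. All its vertices are joined to $P$ by tree paths in $\operatorname{Ann}(x;k,3k)$. For $\rho\le\rho'$, choose $a\in\lceil\rho n\rceil\mathbb Z^2$ in this box. Choose $b$ in the same way for the other side of $\gamma$. ∎

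Let $\mathcal T_n(z)$ be the set of paths of $T(B(z,8n))$ that are contained in $B(z,4n)$. By (O2), it includes every path in $B(z,4n)$ that lies in $T$ or is optimal in a larger box. Let $V_n(z)$ be the largest number of edge-disjoint paths in $\mathcal T_n(z)$ of diameter at least $n$. We omit $z$ when $z=0$.

**Lemma 2.** *All moments of $V_n$ are bounded uniformly in $n$.*

**Proof.** Let $j\le n$ be large and put $m=n/j$. By (P2) and the start of the previous proof, the following holds outside an event of probability $Cj^2e^{-cj}$: each path counted by $V_n$ has a $p_m$-open subpath of diameter at least $n/10$. This subpath crosses one of $Cj^2$ fixed annuli with radii $m$ and $2m$. By RSW and BK, such an annulus has $j$ edge-disjoint $p_m$-open crossings with probability at most $e^{-cj}$. Hence $\mathbb P(V_n>Cj^3)\le Cj^2e^{-cj}$. For $j>n$ this is trivial, since $V_n\le Cn^2$. ∎

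The next two lemmas are proved in the Appendix. The first is a greedy lattice animal bound of the kind found in [CGGK].

**Lemma 3.** *For $z\in s\mathbb Z^2$, let $W_z\ge0$ be the translates of a function of the weights in $B(12s)$. Given a family of paths in $B(4Ks)$, each of diameter at least $Ks$, let $A$ be the set of $z\in s\mathbb Z^2$ such that one of the paths meets $B(z,s)$. There is a random variable $\mathcal R$ with $\|\mathcal R\|_4\le CK^{2/3}$ such that, for all such families,*
$$\sum_{z\in A}W_z\le(C|A|+\mathcal R)\,\|W_0\|_4 .$$

Take $W_z$ to be the indicator that $z$ is *bad*. We obtain an absolute constant $\beta_0>0$ such that, if each $z$ is bad with probability at most $\beta_0$, then
$$A\text{ contains at least }c|A|-\mathcal R\text{ good points at mutual distances at least }100s.\tag{3.1}$$
Note also that $|A|\ge K$.

**Lemma 4.** *Consider weights on a finite set of edges. For each edge fix one of four rules for combining two weights: the first, the second, the minimum, or the maximum. If an event $\mathcal E$ contains the combination of every $\tau\in\mathcal A$ with every $\tau'\in\mathcal A'$, then $\mathbb P(\mathcal E)\ge\mathbb P(\mathcal A)\mathbb P(\mathcal A')$. The analogous bound holds when several configurations are combined successively.*

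## 4. The pattern theorem

A *pattern of radius $r_1$* is a measurable property of a path $\sigma\subset D(0,r_1)$ together with the weights in $D(0,r_1)$. It *occurs on $\gamma$ at $o$* if, after translation by $-o$, some subpath of $\gamma$ and the weights have this property.

Let $C_0\ge100$ be an absolute constant, to be fixed below. The pattern is *$\delta$-admissible at scale $s$* if we can find

- numbers $h,r_2$ with $\delta s\le h\le r_1/100$ and $8r_1\le r_2\le s$,
- a box $\Lambda'$ with $D(0,r_2)\subset\Lambda'\subset B(20s)$, and vertices $a',b'\in\Lambda'$,

such that, with probability at least $\delta$, the path $\gamma'=[a',b']$ in $T(\Lambda')$ has two sets of vertices $S_1,S_2$ with the following properties.

**(A1)** The distance between $S_1$ and $S_2$ is at least $C_0h$. Every vertex of $\gamma'$ in $D(0,2r_2)$ lies in $D(0,r_1)\cup S_1\cup S_2$.

**(A2)** Some $\lambda_s$-open subpath of $\gamma'$ in $D(0,r_2)$ runs from $u'\in S_1$ to $v'\in S_2$, where $u',v'\notin D(0,r_2-h)$.

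**(A3)** If $x\in S_1$ and $y\in S_2$ lie in $D(0,2r_1)$, then $\gamma'[x,y]\subset D(0,r_2)$ and the pattern occurs on $\gamma'[x,y]$ at $0$.

**Theorem 3.** *For all $\delta,\beta>0$ there are $K$ and $s_0$ with the following property. Suppose that $s\ge s_0$, $n\ge Ks$, and a pattern is $\delta$-admissible at scale $s$. Then, with probability at least $1-\beta$, it occurs on every path in $\mathcal T_n$ of diameter at least $n$.*

The proof finds many places along a path where the pattern can be inserted at bounded cost. If the path had no occurrence before, the place of insertion can be recovered afterwards. Hence paths with no occurrence are rare.

**Proof.** *Step 1: fixed endpoints.* We work in $T(B(8n))$. Let $\eta\in\mathcal T_n$ have diameter at least $n$, and let $x$ split it into two parts of diameter at least $n/2-1$. Apply Lemma 1(d) with parameter $1/100$ and Lemma 1(c) with parameter $1/1000$, with total failure probability $\beta/2$. We obtain a constant $\rho>0$ and points $a,b\notin B(x,n/100)$ of a fixed grid. The path $[a,b]$ passes through $x$, and its part in $B(x,10\rho n)$ lies on $\eta$.

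Choose a point $y$ of a fixed grid within distance $\rho n$ of $x$, and put $Q=B(y,5\rho n)$. The number of possible triples $(a,b,y)$ is bounded. So fix one, with $a,b\notin B(y,10\rho n)$, and write $\gamma=[a,b]$. It suffices to show that
$$\mathcal B=\{\gamma\text{ meets }B(y,\rho n),\text{ and the pattern occurs on }\gamma\text{ at no point of }Q\}$$
has probability tending to zero as $n/s\to\infty$, uniformly over the patterns.

*Step 2: sockets.* Let $L=K_0s$, where $K_0$ is an absolute constant chosen below. Apply Lemma 1(a),(b) at scale $L$ with parameter $1/4$. This gives $M$ and levels $\lambda=\lambda_m$ and $p=p_m$, where $m=\varepsilon L$. We call $\lambda$-open edges *low*.

Put $R_0=L/10$. Using Lemma 1(c), choose successively $R_j\le R_{j-1}/100$, for $1\le j\le M+1$, such that $L$-deep vertices within distance $8R_j$ are joined by a tree path of diameter at most $R_{j-1}/10$. Then choose $R_*$ such that $L$-deep vertices within distance $R_*$ are joined by a tree path of diameter at most $R_{M+1}/20$.

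Call $z\in L\mathbb Z^2$ *regular* if the events from Lemma 1 behind all these statements hold around $z$. We can arrange that this has probability at least $1-\beta_0$, with all ratios to $L$ being absolute constants. Choose $K_0$ so that $m\ge s$, $R_{M+1}\ge100s$ and $R_*\ge C_0s$.

We say that $\gamma$ has a *socket at $z$* if the following hold for some $R=R_j$ and some $o\in\lfloor R/100\rfloor\mathbb Z^2$ with $D(o,4R)\subset B(z,3L)$.

**(S1)** The edges of $\gamma$ in $B(z,4L)$ are $p$-open. A $p$-open circuit in $\operatorname{Ann}(z;3L,4L)$ surrounds $z$. Low paths in $B(z,5L)\setminus D(o,4R)$ have diameter less than $L/10$.

**(S2)** The path $\gamma$ is a concatenation $\gamma^-\kappa\gamma^+$, where $\kappa\subset D(o,R/2)$ contains an edge that is not low. The sets $\gamma^-\cap D(o,4R)$ and $\gamma^+\cap D(o,4R)$ are at distance at least $R_*$.

**(S3)** Let $u_0,u$ be the first vertices of $\gamma$ in $D(o,3R)$ and $D(o,R)$, and let $v_0,v$ be the last ones. Then $\gamma[u_0,u]$ and $\gamma[v,v_0]$ are low.

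Suppose that $z$ is regular, $B(z,8L)\subset Q$, and $\gamma$ meets $B(z,L)$. We check that $\gamma$ has a socket at $z$.

The part of $\gamma$ in $B(z,4L)$ is $L$-deep, so (S1) follows from Lemma 1(a),(b). Moreover, $\gamma$ has an edge $f$ in $B(z,2L)$ that is not low, and at most $M$ such edges in $B(z,4L)$. So one of the $M+1$ disjoint Euclidean annuli around $f$ with radii $R_j/2$ and $R_{j-1}/4$ contains none of them. Take $R=R_j$ and let $o$ be the grid point nearest to $f$. By the choice of $R_j$, the paths $\gamma[u_0,u]$ and $\gamma[v,v_0]$ lie in that annulus, which gives (S3). Finally, let $\kappa$ be the maximal subpath through $f$ in $D(o,R/4)$. Its diameter exceeds $R/10$, so (S2) follows from the choice of $R_*$.

*Step 3: four configurations.* For $z$ with $B(z,8L)\subset Q$, let $\mathcal E_z$ be the event that the pattern occurs on $[a,b]$ at a point of $B(z,3L)$, and at no point of $Q\setminus B(z,5L)$. We will prove
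$$\mathbb P(\mathcal B,\ \gamma\text{ has a socket at }z)\le C(\delta)\,\mathbb P(\mathcal E_z).\tag{4.1}$$

At the cost of a factor $C(\delta)$, we fix $o$, $R$, and points $\bar u,\bar v$ on the circle of radius $R$ around $o$ within distance $2h$ of $u,v$. We translate the admissibility event to $o$. In the same way we fix points $\bar u',\bar v'$ on the circle of radius $r_2$ within distance $2h$ of $u',v'$.

Join $\bar u'$ to $\bar u$ and $\bar v'$ to $\bar v$ by curves $\Gamma_1$ and $\Gamma_2$. In polar coordinates around $o$, let the radius and the angle vary linearly along each curve. Choose the angles to change by at most $4\pi$ and never to coincide modulo $2\pi$. The ends of the two curves are at distance at least $(C_0-4)h$ on each circle, so the curves are at distance at least $cC_0h$. A point of $\Gamma_i$ within distance $30h$ of either circle is within distance $Ch$ of the end of $\Gamma_i$ on that circle. Here $c$ and $C$ are absolute. Let $U_i$ be the set of vertices within Euclidean distance $10h$ of $\Gamma_i$.

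Say that a configuration is *blocked outside* a set of vertices if every $p$-open path in $D(o,4R)$ avoiding that set has diameter less than $h$. This event is increasing in the weights. By RSW it has probability at least $c(\delta)$. Consider four events.

- $\mathcal A_1$: $\gamma$ has a socket with the fixed data, the pattern occurs on $\gamma$ at no point of $Q\setminus B(z,5L)$, and the configuration is blocked outside $\gamma$.
- $\mathcal A_2$: (A1)–(A3) hold around $o$ with the fixed data, and the configuration is blocked outside $\gamma'\cup D(o,r_1)$.
- $\mathcal A_3$: the configuration is blocked outside the empty set.
- $\mathcal A_4$: each $U_i$ contains a connected low subgraph with a circuit around each end of $\Gamma_i$, at Euclidean distance between $3h$ and $5h$ from that end.

By RSW, $\mathcal A_3$ and $\mathcal A_4$ have probability at least $c(\delta)$.

For $\mathcal A_1$, fix a lattice path $\gamma$ from $a$ to $b$. Condition on the weights on $\gamma$ and on all edges not contained in $D(o,4R)$. This determines the first two requirements for that path. By (O2), the event that $\gamma$ is optimal is increasing in the remaining weights. So, by the Harris inequality, adding the blocking requirement costs a factor at most $C(\delta)$. Summing over $\gamma$, we see that $C(\delta)\mathbb P(\mathcal A_1)$ bounds the left side of (4.1) with the data fixed.

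The same argument, conditioning on the weights on $\gamma'$ and in $D(o,r_1)$, gives $\mathbb P(\mathcal A_2)\ge c(\delta)$.

Take $\tau^{i}\in\mathcal A_i$ for $i=1,\dots,4$. Call an edge *inner* if both its ends lie in $D(o,r_2)$, and *outer* if one of its ends lies outside $D(o,R)$. Use $\tau^1$ on outer edges, $\tau^2$ on inner edges, and $\max(\tau^1,\tau^2,\tau^3)$ on all other edges. Then *lower* the edges contained in $U_1$ or in $U_2$ by taking the minimum with $\tau^4$. Call the result $\tilde\tau$. By Lemma 4, (4.1) will follow once we show that $\tilde\tau\in\mathcal E_z$.

*Step 4: the new path.* Here $\gamma$ refers to $\tau^1$ and $\gamma'$ to $\tau^2$. Put
$$F_0=D(o,r_1),\qquad F_1=U_1\cup\big(\gamma^-\setminus D(o,R-3h)\big)\cup\big(S_1\cap D(o,r_2+3h)\big),$$
and define $F_2$ in the same way from $U_2,\gamma^+,S_2$. By (S2), (A1) and the properties of the curves, we can fix $C_0$ so large that
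$$\operatorname{dist}\big(F_1\cap D(o,4R),\,F_2\cap D(o,4R)\big)\ge10h.\tag{4.2}$$

Furthermore,
$$\tilde\tau\text{ is blocked outside }F_0\cup F_1\cup F_2.\tag{4.3}$$
To see this, suppose that a $p$-open path in $D(o,4R)$ with diameter in $[h,h+1)$ avoids these sets. It has no lowered edge. If it has an inner edge, it lies in $D(o,r_2+3h)$ and is $p$-open for $\tau^2$, contrary to $\mathcal A_2$ and (A1). If it has an outer edge, it avoids $D(o,R-3h)$ and is $p$-open for $\tau^1$, contrary to $\mathcal A_1$. Otherwise it contradicts $\mathcal A_3$.

We next show that $\gamma[a,u_0]$ lies in the tree of $\tilde\tau$; the same argument applies to $\gamma[v_0,b]$. Suppose that an edge $f$ of $\gamma[a,u_0]$ does not, and let $w$ be its end nearer to $a$. The weight of $f$ is unchanged. By (O1), a path $\zeta$ of lighter edges leads from $w$ to the other end of $f$. It must enter $D(o,2R)$, and until then its weights are those of $\tau^1$.

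- If $f$ is $p$-open, then so is $\zeta$. Since $\tau^1$ is blocked outside $\gamma$, the path $\zeta$ meets $\gamma\cap D(o,3R)$ before entering $D(o,2R)$.
- If $f$ is $p$-closed, then by (S1) it is not contained in $B(z,4L)$. So $\zeta$ first meets the circuit of (S1). This circuit is lighter than $f$ and also meets $\gamma[v_0,b]$.

In both cases a path that is lighter than $f$ for $\tau^1$ joins $w$ to a vertex of $\gamma$ beyond $f$. This contradicts (O1).

Now let $\xi$ be the tree path from $u_0$ to $v_0$ for $\tilde\tau$. By (S3), (A2) and $\mathcal A_4$, a low path joins $u_0$ to $v_0$; here we use $\lambda_s\le\lambda$. Hence $\xi$ is low, and by (S1) it stays in $B(z,4L)$.

Let $x$ be the last vertex of $\xi$ in $F_1$, let $x'$ be the next vertex of $\xi$ that lies in $F_2$, and put $P=\xi[x,x']$. No edge of $P$ was lowered.

Suppose that $P$ avoids $F_0$. By (4.2) and (4.3) it then avoids $D(o,2R)$. So it is low for $\tau^1$ and joins $\gamma^-$ to $\gamma^+$. This contradicts (O1), because $\kappa$ is not low.

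Thus $P$ meets $F_0$, and by (4.3) it lies in $D(o,2r_1)$. It follows that $x\in S_1$ and $x'\in S_2$. By (A3), the graph $P\cup\gamma'[x,x']$ consists of inner edges. Replacing $\tilde\tau$ by $\tau^2$ on this graph only raises weights off $P$. By (O2), both $P$ and $\gamma'[x,x']$ are therefore optimal in it for $\tau^2$, so they are equal. The weights in $D(o,r_1)$ are those of $\tau^2$, so the pattern occurs on $P$ at $o$.

The tree path from $a$ to $b$ for $\tilde\tau$ is the sum modulo $2$ of $\gamma[a,u_0]$, $\xi$ and $\gamma[v_0,b]$. It contains $P$, and outside $B(z,4L)$ it is contained in $\gamma$. So an occurrence on it at a point of $Q\setminus B(z,5L)$ would also be an occurrence on $\gamma$ for $\tau^1$. Hence $\tilde\tau\in\mathcal E_z$, and (4.1) is proved.

*Step 5: counting.* If $\mathcal E_z$ and $\mathcal E_{z'}$ both occur, then $|z-z'|\le8L$. Hence $\sum_z\mathbb P(\mathcal E_z)\le C$. On $\mathcal B$ the path $\gamma$ crosses $\operatorname{Ann}(y;\rho n,2\rho n)$. By (3.1) and Step 2, it then has at least $c\rho n/L$ sockets, except on an event whose probability tends to zero as $n/s\to\infty$. Summing (4.1) over $z$ gives
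$$\mathbb P(\mathcal B)\le C(\delta)L/(\rho n)+o(1).\qquad∎$$

## 5. The length of optimal paths

In this section and in Section 6.1, all scales of the form $n,k,s,S$ are powers of $2$. Let $X_n(\varepsilon)$ be the largest length of a path in $\mathcal T_n$ of diameter at most $\varepsilon n$, and let $X_n=X_n(8)$ be the largest length of any path in $\mathcal T_n$. Let $Y_n$ be the smallest length of a path in $\mathcal T_n$ of diameter at least $n$. We write $X_n(z)$ and $Y_n(z)$ for the translates of $X_n$ and $Y_n$ to a vertex $z$.

**Proposition 1.** *There are numbers $\ell_n>0$ such that, for $k\le n$, $\varepsilon\le8$ and $u>0$,*
$$(n/k)^{3/4}\ell_k\le\ell_n\le C(n/k)^2\ell_k,\tag{5.1}$$
$$\|X_n(\varepsilon)\|_8\le C\varepsilon^{1/2}\ell_n,\tag{5.2}$$
$$\mathbb P(Y_n<u\ell_n)\le Cu.\tag{5.3}$$

**Proof.** *Step 1: upper bounds.* Let $Z_n(z)$ count the edges that have an end in $B(z,n)$ and lie on a path of $\mathcal T_n(z)$ with both ends on $\partial B(z,2n)$. Define
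$$\ell_n=\max_{k\le n}\,(n/k)^{3/4}\|Z_k\|_8 .$$
For $k\le n/4$, (O2) gives $Z_n\le\sum_zZ_k(z)$, where $z$ runs over $k\mathbb Z^2\cap B(n+k)$. The summands have finite range of dependence, so Rosenthal's inequality gives
$$\|Z_n\|_8\le C(n/k)^2\,\mathbb EZ_k+C(n/k)^{1/4}\|Z_k\|_8.\tag{5.4}$$
This and the definition of $\ell_n$ imply (5.1).

Let $\gamma\in\mathcal T_n$, and consider an edge of $\gamma$ at distance $d\ge32$ from the set of its ends. It is counted by $Z_k(z)$, where $d/64<k\le d/32$ and $z\in k\mathbb Z^2$ is within distance $Ck$ of an end. Therefore
$$X_n(\varepsilon)\le C+C\sum_{k\le\varepsilon n}\ \max_{z\in k\mathbb Z^2\cap B(5n)}Z_k(z).$$
The maximum has $L^8$ norm at most $C(n/k)^{1/4}\|Z_k\|_8\le C(k/n)^{1/2}\ell_n$. Since $\ell_n\ge cn^{3/4}$, and $X_n(\varepsilon)=0$ if $\varepsilon n<1$, we obtain (5.2).

*Step 2: a long path at record scales.* Call $n$ a *record* if $\ell_n=\|Z_n\|_8$. There are infinitely many records. Otherwise $\ell_n=O(n^{3/4})$, contradicting (5.2) and $X_n\ge n$.

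Let $n$ be a large record and put $s=n/K_1$. For a large absolute constant $K_1$, the last term of (5.4) with $k=s$ is at most $\ell_n/2$. Hence $\mathbb EZ_s\ge c\ell_s$. By the Paley–Zygmund inequality, $\mathbb P(Z_s\ge c\ell_s)\ge c$.

By Menger's theorem, a set of at most $V_s$ vertices meets all tree paths from $B(s)$ to $\partial B(2s)$. Each edge counted by $Z_s$ either touches this set or lies on a path of $\mathcal T_s$ between two of its vertices. Thus $Z_s\le5V_s^2X_s$. Lemma 2 now gives an absolute constant $c_1$ with
$$\mathbb P(X_s\ge c_1\ell_s)\ge c_1.\tag{5.5}$$

*Step 3: an admissible pattern.* We make finitely many choices of constants, using (5.2) and Lemma 1 at scale $s$, with total failure probability at most $c_1/2$.

Choose $\varepsilon_1$ so that $X_s(8\varepsilon_1)\le c_1\ell_s/10$. By Lemma 1(b), there are a level $\lambda\le\lambda_s$ and a constant $M$ such that at most $M$ of the $\varepsilon_1s$-deep edges in $B(5s)$ are $\lambda$-closed. Choose $\varepsilon_2<\varepsilon_1$ so that $X_s(8\varepsilon_2)\le c_1\ell_s/(10M)$.

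Let $\gamma\in\mathcal T_s$ have length at least $c_1\ell_s$. Call an edge of $\gamma$ *safe* if it is $\lambda$-open and, on each side of it, $\gamma$ continues by a $\lambda$-open path reaching distance $\varepsilon_2s$. The other edges are covered by two subpaths of diameter at most $8\varepsilon_1s$ and $M$ subpaths of diameter at most $8\varepsilon_2s$. So at least $c_1\ell_s/2$ edges are safe.

Put $r_2=\varepsilon_2s/100$. Using Lemma 1(c), choose successively $r_1\le r_2/8$, $r_0\le r_1/10$ and $h\le r_1/100$, all fixed multiples of $s$, such that for $r_2$-deep vertices $x,y$:

- $|x-y|\le4r_1$ implies $\operatorname{diam}[x,y]\le r_2/2$;
- $|x-y|\le2r_0$ implies $\operatorname{diam}[x,y]\le r_1/2$;
- $|x-y|\le C_0h$ implies $\operatorname{diam}[x,y]\le r_1/10$.

For some $o$ in a fixed finite grid, $D(o,r_0)$ contains at least $c_2\ell_s$ safe edges, where $c_2$ is absolute. Let $x$ be an end of one of them. Lemma 1(d), with parameter $\varepsilon_2/4$, gives grid points $a',b'\notin B(x,25r_2)$ such that $\gamma'=[a',b']$ contains the maximal subpath of $\gamma$ through $x$ in $B(x,25r_2)$. That subpath is $\lambda$-open, and all vertices of $\gamma'$ in $D(o,2r_2)$ are $r_2$-deep.

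Let $\sigma$ be the maximal subpath of $\gamma'$ through $x$ in $D(o,r_1)$. By the second implication it contains all safe edges in $D(o,r_0)$. Let $S_1$ and $S_2$ be the vertices of $\gamma'$ in $D(o,2r_2)$ that come before and after $\sigma$. The third implication gives (A1), and the first gives (A3) for the pattern "$|\sigma|\ge c_2\ell_s$". The maximal subpath through $x$ in $D(o,r_2)$ gives (A2).

There are boundedly many choices of $(o,a',b')$. Fixing the most likely one and translating by $-o$, we see that the pattern is $\delta$-admissible at scale $s$, with $\delta$ absolute.

*Step 4: lower bounds.* By Theorem 3 and (5.1), there is a scale $n_1$, a fixed multiple of the record $n$, such that $\mathbb P(Y_{n_1}<c\ell_{n_1})\le\beta_0$. Apply (3.1) at scale $n_1$, calling $z$ good if $Y_{n_1}(z)\ge c\ell_{n_1}$. A long path that meets $B(z,n_1)$ has a subpath in $\mathcal T_{n_1}(z)$ of diameter at least $n_1$. Hence, for all large $K$,
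$$\mathbb P(Y_{Kn_1}<cK\ell_{n_1})\le\mathbb P(\mathcal R\ge cK)\le CK^{-4/3}.\tag{5.6}$$

By (5.2), it follows that $\ell_{Kn_1}\ge cK\ell_n$. For a large absolute $K$ this exceeds $(Kn_1/n)^{3/4}\ell_n$, so there is another record in $(n,Kn_1]$. Consecutive records therefore have bounded ratio.

Now let a scale $n'$ and a large $K$ be given. If $n'/K$ is large, apply (5.6) with a scale $n_1$ of order $n'/K$. By (5.1),
$$\mathbb P(Y_{n'}<c\ell_{n'}/K)\le CK^{-4/3}.$$
If $n'/K$ is bounded, the same holds because $Y_{n'}\ge n'\ge c\ell_{n'}/n'$. This proves (5.3). ∎

## 6. Proofs of the main theorems

### 6.1. Proof of Theorem 1

For $t\in(0,1]$, define
$$\Phi_s^t(z)=\max\sum_i\big(\psi(\gamma_i)-t|\gamma_i|\big).$$
The maximum is over all families, possibly empty, of edge-disjoint paths $\gamma_i\in\mathcal T_s(z)$ of diameter at least $s$. This variable is nonnegative and depends only on the weights in $B(z,12s)$. Also $\Phi_s^1=0$. We will lower $t$ by a fixed factor each time the scale grows by a fixed factor.

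**Lemma 5.** *There are absolute constants $N$, $\delta_1$ and $s_0$ with the following property. Let $s\ge s_0$ and $\|\Phi_s^t\|_4\le t\ell_s$. Call a path $\sigma\subset D(0,2Ns)$* wasteful *if its ends are joined by an open path in $D(0,2Ns)$ of length at most $t(|\sigma|-\ell_s)$. This pattern is $\delta_1$-admissible at scale $16Ns$.*

**Proof.** We force an optimal path around a long U-shaped corridor whose two legs are joined by a short open bridge.

*The bridge.* Let $Q=[-3s,3s]\times[-s,s]$. By RSW, with probability at least $2c_0$ the rectangle $[-2s,2s]\times[-s/2,s/2]$ has an open horizontal crossing and is surrounded by a closed dual circuit in $Q$.

On this event the path of $T(B(8s))$ between the ends of the crossing is open, so it lies in $Q$. The path that realizes its shortcut length is also open and lies in $Q$. That length is at most $tX_s+\Phi_s^t$. By Markov's inequality there is an absolute $C_1$ such that the event
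$$E_1=\{Q\text{ contains an open path of length at most }C_1t\ell_s\text{ from }\{-2s\}\times\mathbb Z\text{ to }\{2s\}\times\mathbb Z\}$$
has probability at least $c_0$. This event is decreasing in the weights.

*The corridor.* Let $N$ be a large multiple of $40$. Put $r_1=2Ns$, $r_2=16Ns$, $h=r_1/C_0$ and $\Lambda'=B(2r_2)$, and assume $h\ge100s$. Let $\Gamma$ be the polygonal line through
$$a'=(-l,-2s),\quad(-s,-2s),\quad(-s,Ns),\quad(s,Ns),\quad(s,-2s),\quad b'=(l,-2s),$$
where $l=\lfloor r_2-h/2\rfloor$. Let $U$ and $U^+$ be its neighbourhoods of radius $s/10$ and $s/2$. Put $\lambda=\lambda_{\varepsilon s}$, with $\varepsilon$ chosen below.

Let $E_2$ be the event that $U$ contains a connected $\lambda$-open subgraph with circuits around $a'$ and $b'$, lying within distance $s/10$ of these points. By RSW, $\mathbb P(E_2)\ge e^{-C(\varepsilon)N}$.

Cover the set of points at distance $3s/10$ from $\Gamma$ by $CN$ boxes $B(y,s/50)$ centred on that set. For each $y$, consider the event that no $\lambda$-open path crosses $\operatorname{Ann}(y;s/50,s/10)$. These events are increasing and do not depend on the edges in $U$. Together they prevent $\lambda$-open paths from $U$ from leaving $U^+$.

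Let $E_3'$ be the intersection of those events whose annulus meets $Q$, and let $E_3''$ be the intersection of the others. There are boundedly many of the first kind. So by (P2) we can fix $\varepsilon$ such that $\mathbb P(E_3')\ge1-c_0/2$. Also $\mathbb P(E_3'')\ge e^{-CN}$. Independence and the Harris inequality give
$$\mathbb P(E_1\cap E_2\cap E_3'')\ge c_0\,\mathbb P(E_2)\mathbb P(E_3''),\qquad\mathbb P\big(E_2\cap E_3''\setminus E_3'\big)\le\tfrac12c_0\,\mathbb P(E_2)\mathbb P(E_3'').$$
Hence all four events occur with probability at least $e^{-C_2N}$, where $C_2$ is absolute.

*The length.* The variables $Y_s((0,20js))$, $1\le j\le N/40$, are independent. Let $E_4$ be the event that at least half of them are at least $u\ell_s$. By (5.3),
$$\mathbb P(E_4^c)\le2^{N/40}(Cu)^{N/80}.$$
For a small absolute constant $u$ this is at most $e^{-C_2N}/2$, whatever the value of $N$. Now fix $N$ so large that $uN/80\ge C_1+1$.

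Suppose that all five events occur, and let $\gamma'=[a',b']$ in $T(\Lambda')$. Let $u'$ be its first vertex on the circuit around $a'$, and $v'$ its last vertex on the circuit around $b'$. By (O1), $\gamma'[u',v']$ is $\lambda$-open. So $\gamma'\subset U^+\subset D(0,r_2)$. Let $S_1$ and $S_2$ be its vertices outside $D(0,r_1)$ in the left and right half-planes. Then (A1) and (A2) hold.

A subpath of $\gamma'$ from $S_1$ to $S_2$ must pass through the top of the corridor. It meets the bridge of $E_1$ both before and after doing so. Let $\sigma$ be its part from the last such meeting before to the first one after. Then $\sigma\subset D(0,r_1)$. For each $j$ it contains a path of $\mathcal T_s((0,20js))$ of diameter at least $s$. By $E_4$, $|\sigma|\ge(C_1+1)\ell_s$. The bridge therefore shows that $\sigma$ is wasteful, which is (A3). ∎

**Proposition 2.** *There are absolute constants $\eta,\theta\in(0,1)$, $K$ and $s_0$ such that, for $s\ge s_0$ and $t\in(0,1]$,*
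$$\|\Phi_s^t\|_4\le\eta t\ell_s\quad\Longrightarrow\quad\|\Phi_{Ks}^{(1-\theta)t}\|_4\le\eta(1-\theta)t\ell_{Ks}.$$

**Proof.** By Lemma 5 and Theorem 3 there is a scale $n_1$, an absolute multiple of $s$, with the following property. With probability at least $1-\beta_0$, every path in $\mathcal T_{n_1}$ of diameter at least $n_1$ has a wasteful subpath, up to translation. Call $z\in n_1\mathbb Z^2$ good if this holds for $\mathcal T_{n_1}(z)$. None of this depends on $\eta$ or $\theta$.

Let $S=Ks$, with $K$ large, and let $(\gamma_i)$ be a family as in the definition of $\Phi_S$. Let $A$ be the set of $z\in s\mathbb Z^2$ such that some $\gamma_i$ meets $B(z,s)$. By (3.1) at scale $n_1$, the paths meet $B(z,n_1)$ for
$$J\ge c_3|A|-\mathcal R_1$$
good points $z$ at mutual distances at least $100n_1$. Here $c_3$ is absolute and $\|\mathcal R_1\|_4\le CK^{2/3}$.

For each such $z$, some $\gamma_i$ runs from $B(z,n_1)$ to $\partial B(z,4n_1)$. Within this portion take a crossing from $\partial B(z,2n_1)$ to $\partial B(z,3n_1)$, and select a wasteful subpath of it. Removing the $J$ selected subpaths leaves paths of diameter at least $s$. Cut these into pieces with diameters in $[s,2s)$. Each piece belongs to $\mathcal T_s(z)$ for some $z\in A$.

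Replace each piece by its best shortcut and each selected subpath by its bypass. All the open edges used for $\gamma_i$ are within distance $\operatorname{diam}\gamma_i$ of it. Therefore
$$\sum_i\big(\psi(\gamma_i)-t|\gamma_i|\big)\le\sum_{z\in A}\Phi_s^t(z)-t\ell_sJ .$$
Cutting the whole paths into such pieces also gives
$$\sum_i|\gamma_i|\le\sum_{z\in A}V_s(z)X_s(z).$$
By Lemma 2 and (5.2), $\|V_sX_s\|_4\le C\ell_s$. Applying Lemma 3 to both sums yields
$$\sum_i\big(\psi(\gamma_i)-(1-\theta)t|\gamma_i|\big)\le t\ell_s\big((C\eta+C\theta-c_3)|A|+\mathcal R\big).$$
Here $\mathcal R\ge0$ does not depend on the family, and $\|\mathcal R\|_4\le CK^{2/3}$.

Fix $\eta$ and $\theta$ so that $C\eta+C\theta\le c_3$. By (5.1),
$$\|\Phi_S^{(1-\theta)t}\|_4\le CK^{2/3}t\ell_s\le CK^{-1/12}t\ell_S .$$
It remains to take $K$ large. ∎

**Proof of Theorem 1.** Start from $\Phi_{s_0}^1=0$ and iterate Proposition 2. For $S=s_0K^j$ and $t=(1-\theta)^j\le CS^{-c}$, we obtain $\|\Phi_S^t\|_4\le t\ell_S$.

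Given a large $n$, let $S$ be the largest of these scales that is at most $n^{1-\delta}$. By Markov's inequality and (5.3), with probability at least $1-Cn^{2\delta}t^{1/4}$,
$$\Phi_S^t(z)\le t^{1/2}\ell_S\quad\text{and}\quad Y_S(z)\ge t^{1/4}\ell_S\qquad\text{for all }z\in S\mathbb Z^2\cap B(2n).$$
On this event, cut a path $\gamma$ as in the theorem into pieces with diameters in $[S,2S)$. Each piece $\sigma$ lies in some $\mathcal T_S(z)$, so $\psi(\sigma)\le(t+t^{1/4})|\sigma|$. Summing gives $\psi(\gamma)\le2t^{1/4}|\gamma|$. Since $t\le Cn^{-c(1-\delta)}$, the theorem follows for small $\delta$. ∎

### 6.2. Proof of Theorem 2

Call an annulus *obstructed* if, for some $\lambda$, it contains a $\lambda$-open circuit that surrounds a $\lambda$-closed dual circuit, both going around the hole. An optimal path with both ends outside an obstructed annulus cannot visit the hole. Otherwise it would have a $\lambda$-closed edge between two vertices of the open circuit, contrary to (O1).

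Let $G(k,K)$ be the event that $\operatorname{Ann}(k,Kk)$ has two disjoint open crossings and is not obstructed. We claim that for every $\beta>0$ there are $K$ and $k_0$ such that
$$\mathbb P(G(k,K))\le\beta\,\pi_2(k,Kk)\qquad\text{for }k\ge k_0.\tag{6.1}$$

Put $K=4^{J+2}$ and $k_j=4^jk$ for $1\le j\le J$. Let $O_j$ be the event that $\operatorname{Ann}(2k_j,4k_j)$ contains a $\lambda_{\varepsilon k_j}$-open circuit around the origin. Let $N_j$ be the event that $\operatorname{Ann}(k_j,2k_j)$ contains no $\lambda_{\varepsilon k_j}$-closed dual circuit around the origin. By (P2), $\mathbb P(N_j)\le\beta(\varepsilon)$, where $\beta(\varepsilon)\to0$ as $\varepsilon\to0$. By RSW, $\mu=\sum_j\mathbb P(O_j)\ge c(\varepsilon)J$.

Write $\mathcal C$ for the event of two disjoint open crossings, and $O$ for the number of the independent events $O_j$ that occur. The Harris and Chebyshev inequalities give
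$$\mathbb P(\mathcal C,\ O<\mu/2)\le4\,\mathbb P(\mathcal C)/\mu .$$
By independence and (P6),
$$\mathbb P(\mathcal C\cap O_j\cap N_j)\le\pi_2(k,k_j)\,\mathbb P(O_j)\,\beta(\varepsilon)\,\pi_2(4k_j,Kk)\le C\beta(\varepsilon)\,\mathbb P(O_j)\,\mathbb P(\mathcal C).$$
On $G(k,K)$, the event $N_j$ occurs whenever $O_j$ does. Markov's inequality therefore gives
$$\mathbb P(G(k,K),\ O\ge\mu/2)\le2C\beta(\varepsilon)\,\mathbb P(\mathcal C).$$
Taking $\varepsilon$ small and then $J$ large proves (6.1).

Let $g(n)$ be the probability that some open path, optimal in $B(n)$, passes through $0$ and has both ends on $\partial B(n)$. This event implies the independent events $G(k_0K^i,K)$ for all $i$ with $k_0K^{i+1}<n$. Choose $\beta=1/(2C)$, with $C$ from (P6). Multiplying the bounds (6.1) gives
$$g(n)\le Cn^{-\delta}\pi_2(n).$$

Finally, let $n$ be a large power of $2$. As in the construction of the bridge, with probability at least $2c_0$ there is an open path in $\mathcal T_n$ from $\{-2n\}\times\mathbb Z$ to $\{2n\}\times\mathbb Z$. It contains a crossing of the strip $[-n,n]\times\mathbb Z$. By (5.3), this crossing has length at least $c\ell_n$, except on an event of probability $c_0$. Each of its vertices satisfies the translate of the event defining $g(n/2)$. Hence $\ell_n\le Cn^2g(n/2)$.

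Every path of $T$ in $B(n)$ belongs to $\mathcal T_n$, so (5.2) and (P6) complete the proof. ∎

## 7. Further results for invasion percolation

**Proof of Corollary 1.** Almost surely, every open edge that touches $\mathcal S$ belongs to $\mathcal S$. Otherwise all edges invaded after some time would be open, and there would be an infinite critical cluster. For $x\in\mathcal S$, the path $\gamma$ of $T$ from $0$ to $x$ lies in the invasion tree. It follows that $d_{\mathcal S}(0,x)\le\psi(\gamma)$.

Let $n$ be the least power of $2$ with $\gamma\subset B(n)$. Then $n\ge|x|$ and $\operatorname{diam}\gamma\ge n/2$. The first statement now follows from Theorem 1 and the Borel–Cantelli lemma.

If $x$ and $y$ lie in the same critical cluster, the path $\gamma$ of $T$ between them is open by (O1). So $d_{\rm chem}(x,y)\le\psi(\gamma)$. Apply Theorem 1 at all scales $2^jn$, $j\ge0$, and use the least one for which $\gamma\subset B(2^jn)$. After halving $\delta$, this gives the second statement. ∎

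**Proof of Corollary 2.** Write $\ell_n$ also for the value at the least power of $2$ that is at least $n$. The expected hitting time of $\partial B(n)$ equals $\sum_x\deg(x)v(x)$. Here $v$ is the potential when a unit current flows from $0$ to the grounded set $\partial B(n)$.

In $\mathcal S$ we have $v\le d_{\mathcal S}(0,\partial B(n))$. By Theorem 1 and (5.2), for any $\beta>0$ and all large $n$, with probability at least $1-\beta$,
$$H_n\le C(\beta)\,n^{-\delta}\ell_n\,|\mathcal S\cap B(n)|.$$

By RSW, for small $\varepsilon$ the following circuits around the origin exist with probability at least $1-\beta$:

- open circuits in $\operatorname{Ann}(\varepsilon^4n,\varepsilon^3n)$ and $\operatorname{Ann}(\varepsilon n,n)$;
- closed dual circuits in $\operatorname{Ann}(\varepsilon^3n,\varepsilon^2n)$ and $\operatorname{Ann}(2\varepsilon^2n,\varepsilon n)$.

The critical clusters of the two open circuits are connected in $T$, by (O1). Let $\sigma$ be the path of $T$ joining these two subtrees. It lies in $B(n)$ and has diameter at least $\varepsilon^2n$. Every path of $T$ from $B(\varepsilon^4n)$ to $\partial B(n)$ contains it.

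In the invasion tree the whole current therefore passes along $\sigma$, and $v\ge|\sigma|$ on $\mathcal S\cap B(\varepsilon^4n)$. By (5.1), (5.3) and a union bound over boundedly many boxes, $|\sigma|\ge c(\beta)\ell_n$ with probability at least $1-\beta$. Then
$$H_n^{\rm tree}\ge c(\beta)\,\ell_n\,|\mathcal S\cap B(\varepsilon^4n)|.$$

Járai [J] showed that the ratio of $|\mathcal S\cap B(n)|$ to $n^2\,\mathbb P(0\leftrightarrow\partial B(n)\text{ at }p_c)$ is tight in $(0,\infty)$. So the two volumes above are comparable with probability at least $1-\beta$. Since $\beta$ is arbitrary, the corollary holds with $\delta/2$. ∎

## Appendix: Two general inequalities

**Proof of Lemma 3.** Identify $s\mathbb Z^2$ with $\mathbb Z^2$ and normalize so that $\|W_0\|_4=1$. The variables $W_z$ have bounded range of dependence. Each component of $A$ has at least $K$ points. Joining the components to the horizontal axis and adding the axis therefore multiplies $|A|$ by at most a constant. So we may assume that $A$ is a connected subset of $B(5K)$.

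For $j\ge0$, call $z$ *$j$-heavy* if $W_z>2^j$. This has probability at most $16^{-j}$. Tile the lattice by squares of side $4^j$. The number of $j$-heavy sites in a tile has a bounded exponential moment, uniformly in $j$, and these numbers have bounded range of dependence.

The set $A$ meets a connected set of at most $C(4^{-j}|A|+1)$ tiles. There are at most $CK^2C^i$ connected sets of $i$ tiles that meet $B(5K)$. An exponential Chebyshev bound shows that, simultaneously for all $A$, the number of $j$-heavy sites in $A$ is at most
$$C4^{-j}|A|+R_j,\qquad\text{where }\mathbb P(R_j>r)\le CK^2e^{-cr}.$$
In particular $\|R_j\|_4\le C\log(2K)$.

Now use the bound
$$W_z\le1+\sum_{j:\,2^j\le\sqrt K}2^{j+1}\mathbf 1(W_z>2^j)+W_z\mathbf 1(W_z>\sqrt K).$$
Summed over $A$, the first two terms give at most $C|A|+\sum_j2^{j+1}R_j$. The last sum has $L^4$ norm at most $C\sqrt K\log(2K)$.

Sum the third term over all of $B(5K)$. Since $\mathbb E[W_0;W_0>\sqrt K]\le K^{-3/2}$, Rosenthal's inequality bounds the $L^4$ norm of this sum by $C\sqrt K$. ∎

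**Proof of Lemma 4.** By approximation from inside we may assume that $\mathcal A$ and $\mathcal A'$ are compact. The set of combinations is then compact too, which allows the lemma to be iterated.

Replace $\tau_e$ by $1-\tau_e$ on the edges where the rule is the minimum. Fix the weights of both configurations on the edges where the rule is "first" or "second". On the remaining edges the rule is now the maximum. The Ahlswede–Daykin inequality ([AD]; see [KR] for continuous variables) states that, for a product measure,
$$\mathbb P(\mathcal A)\,\mathbb P(\mathcal A')\le\mathbb P(\mathcal A\vee\mathcal A')\,\mathbb P(\mathcal A\wedge\mathcal A').$$
Apply it to the two sections, bound the last factor by $1$, and integrate over the fixed weights. ∎
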